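\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{set}{Setting}
\newtheorem{nota}{Notation}

\newcommand{\Can}{C^{\mathrm{an}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Ad}{\mathbf{A}}

\title{Strong Approximation over Function Fields of Analytic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification 14G22, 20G35, 11E57}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be the function field of a curve $C$ over a complete valued field, and $G$ an absolutely almost simple simply connected group over $F$. We prove that $G$ has strong approximation off a finite set $S$ of closed points if and only if it has weak approximation off $S$ and $S$ meets every connected component of the locus of the Berkovich curve $\Can$ where $G$ is isotropic. For real curves, this gives the exact analogue of the Kneser--Platonov theorem. For $p$-adic curves that analogue is false: if $p\neq 2$, the spin group of a quadratic form of dimension at least $5$ has strong approximation only if the form is isotropic over $F$. The proof uses patching to move the poles of elements of $G(F)$ along paths in $\Can$.
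\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
\textbf{Approximation forte sur les corps de fonctions de courbes analytiques.} Soient $F$ le corps des fonctions d'une courbe $C$ sur un corps valu\'e complet et $G$ un $F$-groupe simplement connexe absolument presque simple. Nous montrons que $G$ v\'erifie l'approximation forte hors d'un ensemble fini $S$ de points ferm\'es si et seulement s'il v\'erifie l'approximation faible hors de $S$ et si $S$ rencontre chaque composante connexe du lieu de $\Can$ o\`u $G$ est isotrope.
\end{abstract}

\section*{Introduction}

Strong approximation is the analogue for algebraic groups of the Chinese remainder theorem. Over a global field it is governed by a theorem of Kneser \cite{Kne}, Platonov \cite{Pla}, Prasad \cite{Pra77} and Margulis \cite{Mar}: an absolutely almost simple simply connected group has strong approximation off a finite set $S$ of places if and only if it is isotropic at some place of $S$.

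The same question arises over the function field $F$ of a curve over an infinite field. Harder \cite{Har} treated quasi-split groups, and Gille \cite[\S5]{Gil} isotropic retract rational ones. Colliot-Th\'el\`ene \cite{CT18} treated homogeneous spaces of semisimple groups when the curve is complex, and Harari and Izquierdo \cite{HI} studied tori. Hu, Liu and Tian \cite{HLT} related the question to integral quadratic forms, and gave an example of a spin group without strong approximation. The positive results on semisimple groups in these works come from unipotent subgroups defined over $F$, so they do not reach anisotropic groups. The arguments used over global fields do not apply either, as the completions of $F$ are not locally compact. To our knowledge, no general criterion was known even over $\mathbb{R}(t)$ or $\mathbb{Q}_p(t)$.

We give such a criterion over any field $K$ which is complete for a non-trivial absolute value, archimedean or not. Let $C$ be a smooth projective geometrically connected $K$-curve, $F$ its function field, and $\Can$ its Berkovich analytification. Each $x\in\Can$ determines a completion $F_x$ of $F$. Let $G$ be an absolutely almost simple simply connected $F$-group. For a finite set $S$ of closed points, let $\Ad^S$ be the restricted product of the fields $F_P$ over the closed points $P\notin S$.

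\begin{defn*}
\begin{enumerate}
\item The group $G$ has \emph{strong approximation off $S$} if $G(F)$ is dense in $G(\Ad^S)$. It has \emph{weak approximation off $S$} if $G(F)$ is dense in $\prod_{P\notin S}G(F_P)$ for the product topology.
\item The \emph{isotropic locus} of $G$ is the set $\Omega_G$ of all $x\in\Can$ such that $G$ is isotropic over $F_x$.
\end{enumerate}
\end{defn*}

The set $\Omega_G$ is open. For a field $E\supseteq F$, let $G(E)^+$ be the subgroup of $G(E)$ generated by the $E$-points of the unipotent radicals of the parabolic $E$-subgroups. We prove the following.

\begin{thm*}
Let $S$ be a finite set of closed points of $C$.
\begin{itemize}
\item (Theorem \ref{closure}) Let $P\notin S$ be a closed point in $\Omega_G$. The closure of $G(F)$ in $G(\Ad^S)$ contains $G(F_P)^+$ if and only if the connected component of $P$ in $\Omega_G$ meets $S$.
\item (Theorem \ref{main}) The group $G$ has strong approximation off $S$ if and only if it has weak approximation off $S$ and $S$ meets every connected component of $\Omega_G$.
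\end{itemize}
\end{thm*}

There is no hypothesis on the type of $G$, on its rationality, or on the characteristic of $K$ or of its residue field. The condition on $S$ has the same shape as the condition on poles in Runge's theorem. Weak approximation is obviously necessary, and we do not study it for its own sake. In the applications below it is either known or a consequence of the first statement.

For real curves $\Omega_G$ is connected, and the classical theorem carries over unchanged.

\begin{cor*}[Corollary \ref{real}]
If $K=\mathbb{R}$, then $G$ has strong approximation off $S$ if and only if it is isotropic over $F_Q$ for some $Q\in S$.
\end{cor*}

A non-archimedean curve is cut into infinitely many pieces by a single point of type 2, and the answer is very different.

\begin{cor*}[Corollary \ref{spin}]
Suppose $K$ is discretely valued, with residue characteristic different from $2$. Let $q$ be a regular quadratic form over $F$ of dimension $3$ or at least $5$, and let $S\neq\emptyset$. Then $\mathrm{Spin}(q)$ has strong approximation off $S$ if and only if $q$ is isotropic over $F$.
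\end{cor*}

Thus, over $\mathbb{Q}_p(t)$, a group may be isotropic at all closed points but two and still fail strong approximation off every finite set (Example \ref{pfister}). Isotropy over $F$ is not the right condition in general either: some $F$-anisotropic groups have strong approximation off every non-empty $S$ (Example \ref{six}).

Our main tool is patching, as developed over fields by Harbater, Hartmann and Krashen \cite{HH}, \cite{HHK09}, and over Berkovich curves by Mehmeti \cite{Meh}. The successive approximation argument in Proposition \ref{patch} is a variant of theirs, and goes back to Cartan's lemma. The principle of moving poles in small steps is Runge's.

Section 1 contains the analytic preliminaries, and Section 2 the facts we need on isotropic groups. In Section 3 we show that a pole at a closed point can be exchanged for a pole at any nearby closed point, as long as $G$ is isotropic in a neighborhood of both. The unipotent subgroups used for this are only defined locally on $\Can$, and patching turns their elements into elements of $G(F)$. In Section 4 we show, by the maximum principle, that a pole cannot be moved out of its component of $\Omega_G$, and we deduce the main theorems. The applications are in Section 5.

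\vspace{0.3cm}
\noindent\textbf{Conventions.} We keep $K$, $C$, $F$ and $G$ as above throughout. If $K=\mathbb{C}$, then $\Can=C(\mathbb{C})$. If $K=\mathbb{R}$, it is the quotient of $C(\mathbb{C})$ by conjugation, and analytic functions are the equivariant holomorphic ones. For the topology of non-archimedean curves we refer to \cite[Chapter 4]{Ber}.

The closed points of $C$ form a dense subset of $\Can$. For such a point $P$, we denote by $\cO_P$ the completed local ring, by $\mathfrak{m}_P$ its maximal ideal, and by $F_P$ its fraction field with the $\mathfrak{m}_P$-adic topology. Any other point $x\in\Can$ is an absolute value on $F$, and $F_x$ is the corresponding completion. The field of germs of meromorphic functions at $x$ is denoted by $\M_x$.

\section{Covers and Poles on Analytic Curves}

We need three facts about functions on $\Can$: an additive decomposition on a cover by two sets, a weak form of Runge's theorem, and the maximum principle.

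\begin{defn}
If $K$ is non-archimedean, a \emph{chart} is a connected strictly affinoid domain $V\subseteq\Can$, and we set $\M(V)=\mathrm{Frac}\,\cO(V)$. If $K$ is archimedean, a \emph{chart} is the image $V$ in $\Can$ of a closed coordinate disc of $C(\mathbb{C})$, and $\M(V)$ is the field of germs of meromorphic functions along $V$. When $K=\mathbb{R}$, we require the disc to be either disjoint from its conjugate, or centered at a real point and defined by a real coordinate.
\end{defn}

Every point has a basis of neighborhoods consisting of charts. In the archimedean case, for a compact set $Y$ bounded by circles, $\cO(Y)$ denotes the algebra of functions which are continuous on $Y$ and analytic in its interior. In all cases $\cO(Y)$ is a Banach algebra for the supremum norm $\|\cdot\|_Y$. For a divisor $D$ on $C$, we use the corresponding notation $\cO(D)(Y)$.

\begin{lm}\label{cover}
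Let $V$ be a chart, $T$ a compact subset of its interior, and $\Sigma$ a finite set of closed points. After shrinking $V$ slightly if $K$ is archimedean, we can find a compact domain $V'\subseteq\Can\setminus T$ with the following properties:
\begin{enumerate}
\item $\Can=V\cup V'$, and $W:=V\cap V'$ does not meet $\Sigma$;
\item for every divisor $D$ supported outside $W$, the sequence
$$0\to H^0(C,\cO(D))\to\cO(D)(V)\oplus\cO(D)(V')\to\cO(W)\to H^1(C,\cO(D))$$
is exact, the middle map being $(f,f')\mapsto f-f'$.
\end{enumerate}
\end{lm}

\begin{proof}
Suppose $K$ is non-archimedean. The closed points of $C$ lying in $V$ are interior to $V$. Hence the compact set $\Can\setminus\mathrm{Int}(V)$ can be covered by finitely many charts which avoid $T\cup(\Sigma\cap V)$ and some interior point of $V$. Their union $V'$ is not the whole curve, so it is affinoid by \cite{FM}. Assertion (2) is the Mayer--Vietoris sequence together with GAGA.

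Suppose $K$ is archimedean. Shrink $V$ so that its boundary avoids $\Sigma$ and $T$ remains in its interior. Let $V'$ be the complement of a slightly smaller concentric open disc. If $g\in\cO(W)$ has trivial class in $H^1(C,\cO(D))$, then $g=f-f'$ with $f$ and $f'$ sections over the interiors of $V$ and $V'$. As $f'$ is analytic near $\partial V$, the function $f=g+f'$ extends continuously to $\partial V$. The same argument applies to $f'$. The rest of (2) is GAGA.
\end{proof}

The next lemma is a special case of Runge's theorem; see \cite[\S3.5]{Ray} for a non-archimedean version. We include a proof which works over any $K$.

\begin{lm}\label{runge}
Let $W$ be as in Lemma \ref{cover}, and let $P\neq Q$ be closed points in the same connected component $O$ of $\Can\setminus W$. Set $A=H^0(C\setminus\{Q\},\cO)$. For every $\nu\geqslant1$, there is a sequence $(\theta_j)$ in $A$ such that $\theta_j\equiv1\bmod\mathfrak{m}_P^\nu$ and $\|\theta_j\|_W\to0$.
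\end{lm}

\begin{proof}
Let $L$ be the residue field of $P$. It is enough to find $\psi\in A$ with $|\psi(P)|>\|\psi\|_W$. Indeed, let $\mathrm{N}:L\otimes_KA\to A$ be the norm map. Then $\mathrm{N}(1-\psi(P)^{-j}\otimes\psi^j)$ vanishes at $P$ and tends to $1$ on $W$, so we may take
$$\theta_j=1-\mathrm{N}\bigl(1-\psi(P)^{-j}\otimes\psi^j\bigr)^\nu .$$

Suppose there is no such $\psi$. Let $B$ be the closure of $A$ in $\cO(W)$. Evaluation at $P$ then extends continuously to $B$, and gives a homomorphism of $L$-algebras $\mathrm{ev}:L\otimes_KB\to L$.

Let $I\subseteq A\otimes_KA$ be the ideal of the diagonal. It is invertible because $C$ is smooth. We claim that $\kappa(P,\cdot)\in L\otimes_KB$ for every $\kappa\in I^{-1}$. Let $\lambda$ be a continuous linear form on $\cO(W)$ which vanishes on $B$. As $\kappa$ is analytic on $(O\setminus\{Q\})\times W$, the function $y\mapsto\lambda(\kappa(y,\cdot))$ is analytic on $O\setminus\{Q\}$. Choose a non-constant $\varphi\in A$, and write
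$$\kappa(y,z)=\frac{\kappa_0(y,z)}{\varphi(y)-\varphi(z)},\qquad\kappa_0\in A\otimes_KA.$$
For $y$ near $Q$ we have $|\varphi(y)|>\|\varphi\|_W$. Expanding in powers of $\varphi(z)/\varphi(y)$, we see that $\lambda(\kappa(y,\cdot))$ vanishes near $Q$. Since $O\setminus\{Q\}$ is smooth and connected, it vanishes identically, and in particular at $P$. Now $B$ is the intersection of the kernels of such forms $\lambda$. This is the Hahn--Banach theorem, which is available in the non-archimedean case because $\cO(W)$ is of countable type \cite[\S10]{Sch}. The claim follows.

Write $1=\sum_i\iota_i\kappa_i$ with $\iota_i\in I$ and $\kappa_i\in I^{-1}$. Specializing the first variable to $P$ and applying $\mathrm{ev}$, we get $1=0$, which is absurd.
\end{proof}

\begin{lm}\label{max}
Suppose $K$ is non-archimedean. Let $Z\subset\Can$ be a non-empty finite set containing no closed point of $C$, and $O$ a connected component of $\Can\setminus Z$. If $f\in F$ has no pole in $O$, then $|f|\leqslant\max_{z\in Z}|f(z)|$ on $O$.
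\end{lm}

\begin{proof}
We may assume $f$ is non-constant. Let $c$ be the maximum in question. The map $f:\Can\to\mathbb{P}^{1,\mathrm{an}}_K$ is finite and flat, hence open and closed. So each connected component of $\{|f|>c\}$ maps onto the complement of the closed disc of radius $c$, and contains a pole of $f$. Such a component avoids $Z$. If it met $O$, it would be contained in $O$, which is impossible.
\end{proof}

\section{The Isotropic Locus}

Let $E$ be a field containing $F$. The subgroup $G(E)^+$ is normal in $G(E)$, and it is trivial if $G_E$ is anisotropic. We will use the following known results.

\begin{enumerate}
\item[(G1)] The unipotent radical of a parabolic $E$-subgroup is isomorphic, as a variety, to an affine space \cite[\S3]{BT65}. If $U^+$ and $U^-$ are the unipotent radicals of any two opposite proper parabolic $E$-subgroups, then $U^+(E)$ and $U^-(E)$ generate $G(E)^+$ \cite[6.2]{BT73}.
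\item[(G2)] If $E$ is a complete non-archimedean field and $G_E$ is anisotropic, then $G(E)$ is bounded. This is the theorem of Bruhat, Tits and Rousseau; see \cite{Pra82}.
\item[(G3)] If $G_{F_P}$ extends to a semisimple group scheme $\mathcal{G}$ over $\cO_P$, then $G(F_P)=G(F_P)^+\,\mathcal{G}(\cO_P)$. See \cite[Lemme 4.5]{Gil} for the isotropic case and \cite{Guo} for the anisotropic one.
\end{enumerate}

\begin{lm}\label{spray}
If $G_E$ is isotropic, there are unipotent radicals $U_1,\dots,U_s$ of parabolic $E$-subgroups whose Lie algebras span $\mathrm{Lie}(G_E)$.
\end{lm}

\begin{proof}
Let $U$ be the unipotent radical of a proper parabolic $E$-subgroup. Since $E$ is infinite, $G(E)$ is Zariski dense, so the $G(E)$-conjugates of $\mathrm{Lie}(U)$ span a submodule of the adjoint representation. Over an algebraic closure, this submodule contains the root space of the highest root, hence all long root spaces. If there are short roots, each is a sum $\alpha+\beta$ with $\alpha$ long and $\beta$ short, and the corresponding structure constant is $\pm1$. So the submodule contains all root spaces, and therefore the differentials of all coroots. The latter span the Lie algebra of a maximal torus, because $G$ is simply connected.
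\end{proof}

\begin{lm}\label{open}
Every $x\in\Omega_G$ is interior to a chart $V$ such that $G$ is isotropic over $\M(V)$. The set $\Omega_G$ is open and dense in $\Can$.
\end{lm}

\begin{proof}
The field $\M_x$ is henselian with completion $F_x$, so a smooth $F$-variety with an $F_x$-point has an $\M_x$-point; see \cite[Section 3]{Meh}. We apply this to the variety of proper parabolic subgroups. The resulting point is defined over $\M(V)$ for a small chart $V$ around $x$. As $\M(V)\subseteq F_y$ for every $y\in\mathrm{Int}(V)$, the set $\Omega_G$ is open.

Let $O\subseteq\Can$ be open and non-empty. Choose a finite separable extension $F'/F$ splitting $G$, and $t\in F$ such that $F/K(t)$ is finite separable. Let $Y$ be a curve with function field $F'$ which is \'etale over $C$ and, by means of $t$, over $\mathbb{A}^1_K$. There is a closed point of $Y$ above $O$ whose residue field $L$ is separable over $K$. The function $t$ maps any small neighborhood of this point in $Y(L)$ onto an open subset of $L$, which contains a generator of $L/K$. We obtain a point of $Y$ having the same residue field as its image $P\in O$. Then $F'$ embeds in $F_P$ over $F$, so $P\in\Omega_G$.
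\end{proof}

\section{Moving Poles by Patching}

The aim of this section is to show that a certain closed subgroup of the adelic group, attached to a closed point $Q\in\Omega_G$, depends only on the connected component of $Q$.

\begin{nota}
Fix a closed embedding $G\subseteq\mathrm{SL}_n$ over $F$, and set $\Ad=\Ad^\emptyset$. For an effective divisor $D=\sum_Rd_RR$, let $\cU_R(D)$ be the group of elements of $G(F_R)\cap\mathrm{SL}_n(\cO_R)$ congruent to $1$ modulo $\mathfrak{m}_R^{d_R}$. The subgroups $\cU(D)=\prod_R\cU_R(D)$ form a basis of neighborhoods of $1$ in $G(\Ad)$.

We regard $G(F_Q)^+$ as a normal subgroup of $G(\Ad)$, concentrated at $Q$. We denote by $\Gamma_Q$ the closure in $G(\Ad)$ of the subgroup $G(F)\,G(F_Q)^+$.
\end{nota}

\begin{set}\label{setting}
Let $V$ be a chart, $T$ a compact subset of its interior, $Q\in T$ a closed point, and $D$ an effective divisor on $C$. Let $\varepsilon:\mathbb{A}^N\to G$ be a morphism over $\M(V)$ such that $\varepsilon(0)=1$ and $d\varepsilon_0$ is surjective. We assume that the matrix entries of $\varepsilon$ are polynomials with coefficients in $\cO(V)$.
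\end{set}

\begin{prop}\label{patch}
In Setting \ref{setting}, there are an integer $k\geqslant0$ and a cover $\Can=V\cup V'$ as in Lemma \ref{cover} with the following property. Let $u\in G(\M(V))$ have no pole on $W$ and be sufficiently close to $1$ on $W$. Then there are $b\in\cO(kQ)(V)^N$ and $\gamma\in G(F)$ such that:
\begin{enumerate}
\item $\gamma=u\,\varepsilon(b)$ on $V$;
\item $\gamma\in\cU_R(D)$ for every closed point $R\in V'$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Coordinates.} Set $A=H^0(C\setminus\{Q\},\cO)$. Choose an $F$-basis $X_1,\dots,X_m$ of $\mathrm{Lie}(G)$, and complete it by $Y_1,\dots,Y_l$ to a basis of $M_n(F)$. We write a matrix as
$$g=1+\sum_i\xi_i(g)X_i+\sum_j\zeta_j(g)Y_j.$$
The tangent space of $G$ at $1$ is $\{\zeta=0\}$. Hence $G$ satisfies equations
$$\zeta=\Phi(\xi,\zeta),$$
where $\Phi$ is an $l$-tuple of polynomials over $F$ with no terms of degree $0$ or $1$. Multiplying all the $X_i$ and $Y_j$ by $\delta\in A\setminus\{0\}$ multiplies the terms of degree $e$ in $\Phi$ by $\delta^{e-1}$. We may therefore assume that $\Phi$ has coefficients in $A$, and that the entries of the $X_i$ and $Y_j$ are sections of $\cO(-D)$ on $C\setminus\{Q\}$.

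\emph{The cover.} Let $\Lambda$ be the differential at $0$ of $\xi\circ\varepsilon$. It is an $m\times N$ matrix of rank $m$ over $\M(V)$. Choose a right inverse $\Lambda'$, and an effective divisor $D_1$ bounding the poles of $\Lambda'$ on $V$. Choose $k\geqslant0$ with $H^1(C,\cO(kQ-D_1))=0$. Apply Lemma \ref{cover}, taking for $\Sigma$ the union of the support of $D_1$ and the set of poles of the coefficients of the affine forms $\xi_i,\zeta_j$.

Consider the continuous linear map
$$\mathcal{L}:\cO(V')^m\oplus\cO(kQ)(V)^N\longrightarrow\cO(W)^m,\qquad(a,b)\longmapsto\Lambda b-a.$$
It is surjective. Indeed, any element of the target is $f-f'$, where $f$ and $f'$ are $m$-tuples of sections of $\cO(kQ-D_1)$ over $V$ and $V'$. As $Q\notin V'$, we may take $a=f'$ and $b=\Lambda'f$. By the open mapping theorem, there is $c>0$ such that every $v$ in the target has a preimage of norm at most $c\|v\|$.

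\emph{Solving the equation on $W$.} Set $\Psi_u(a,b)=\xi(u\,\varepsilon(b))-a$. This is a polynomial map between the same Banach spaces. Its coefficients depend continuously on $u|_W$, and $\Psi_1$ vanishes at $0$ with differential $\mathcal{L}$. So there is a ball around $0$ on which $\Psi_u-\mathcal{L}$ is $\frac1{2c}$-Lipschitz for all $u$ close to $1$.

Set $w_0=0$ and $w_{i+1}=w_i-h_i$, where $\mathcal{L}h_i=\Psi_u(w_i)$ and $\|h_i\|\leqslant c\|\Psi_u(w_i)\|$. As long as the $w_i$ stay in the ball, we have $\|\Psi_u(w_{i+1})\|\leqslant\frac12\|\Psi_u(w_i)\|$ and $\|w_{i+1}\|\leqslant2c\|\Psi_u(0)\|$. Since $\Psi_u(0)\to0$ as $u\to1$, they do stay in it for $u$ close to $1$. Their limit $(a,b)$ satisfies
$$\xi(u\,\varepsilon(b))=a\quad\text{on }W,$$
and tends to $0$ as $u\to1$.

\emph{Gluing.} The coefficients of $\Phi$ lie in $A\subseteq\cO(V')$. For $a$ small, $z\mapsto\Phi(a,z)$ is a contraction of a fixed small ball of $\cO(V')^l$, and also of the corresponding ball of $\cO(W)^l$. Let $z\in\cO(V')^l$ be its fixed point. Since $u\,\varepsilon(b)$ satisfies the equations of $G$, the tuple $\zeta(u\,\varepsilon(b))$ is a small fixed point over $W$. By uniqueness it equals $z|_W$. Thus the matrix $u\,\varepsilon(b)$ on $V$ and the matrix
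$$1+\sum_ia_iX_i+\sum_jz_jY_j$$
on $V'$ agree on $W$. By Lemma \ref{cover}, they come from a matrix $\gamma\in M_n(F)$. The first expression shows that $\gamma\in G(F)$, and the second gives (2).
\end{proof}

\begin{prop}\label{step}
Let $V$ be a chart such that $G$ is isotropic over $\M(V)$. If $P$ and $Q$ are closed points in the same connected component of $\mathrm{Int}(V)$, then $\Gamma_P=\Gamma_Q$.
\end{prop}

\begin{proof}
We may assume $P\neq Q$. By symmetry, it suffices to prove $G(F_P)^+\subseteq\Gamma_Q$. There are opposite proper parabolic subgroups over $\M(V)$, and $\Gamma_Q$ is a group. By (G1), it is therefore enough to show that $U_0(F_P)\subseteq\Gamma_Q$ when $U_0$ is the unipotent radical of a parabolic $\M(V)$-subgroup. Fix $g\in U_0(F_P)$ and an effective divisor $D$.

Choose $U_1,\dots,U_s$ over $\M(V)$ as in Lemma \ref{spray}. For $0\leqslant i\leqslant s$, choose an isomorphism of varieties $\varepsilon_i:\mathbb{A}^{r_i}\to U_i$ with $\varepsilon_i(0)=1$. After multiplying the variables by a suitable non-zero function, we may assume that all coefficients of $\varepsilon_i-1$ lie in $\cO(-D)(V)$. Then
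\begin{equation}\label{integral}
\varepsilon_i(\cO_R^{r_i})\subseteq\cU_R(D)\quad\text{for every closed point }R\in V.
\end{equation}
Let $T\subseteq\mathrm{Int}(V)$ be an arc joining $P$ to $Q$, and set $\varepsilon(b_1,\dots,b_s)=\varepsilon_1(b_1)\cdots\varepsilon_s(b_s)$. We are in Setting \ref{setting}. Let $V'$, $W$ and $k$ be given by Proposition \ref{patch}. As $T$ avoids $W$, the points $P$ and $Q$ lie in the same component of $\Can\setminus W$.

The ring of functions regular outside $\{P,Q\}$ is dense in $F_P$. So there is a tuple $f$ of such functions with $\varepsilon_0(f)\in g\,\cU_P(D)$. Choose $\nu$ such that $\varepsilon_0(\theta f)\in g\,\cU_P(D)$ whenever $\theta\equiv1\bmod\mathfrak{m}_P^\nu$, and let $(\theta_j)$ be given by Lemma \ref{runge}. The elements $\varepsilon_0(\theta_jf)$ tend to $1$ on $W$. For large $j$, Proposition \ref{patch} applies to $u=\varepsilon_0(\theta_jf)$, and provides $b$ and $\gamma$.

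We now examine $\gamma$ at each closed point $R$.
\begin{itemize}
\item If $R\in V'$, then $\gamma\in\cU_R(D)$ by Proposition \ref{patch}.
\item If $R\notin V'$ and $R\neq P,Q$, then $\theta_jf$ and $b$ are regular at $R$, so $\gamma\in\cU_R(D)$ by \eqref{integral}.
\item At $P$, the tuple $b$ is regular, so $\gamma\in u\,\cU_P(D)=g\,\cU_P(D)$.
\item At $Q$, the element $\gamma$ is a product of points of the $U_i$, so $\gamma\in G(F_Q)^+$.
\end{itemize}
Let $h\in G(F_Q)^+\subseteq G(\Ad)$ be the component of $\gamma$ at $Q$. Then $\gamma h^{-1}\in g\,\cU(D)$. Since $D$ was arbitrary, $g\in\Gamma_Q$.
\end{proof}

\begin{cor}\label{move}
If two closed points $P$ and $Q$ lie in the same connected component of $\Omega_G$, then $\Gamma_P=\Gamma_Q$.
\end{cor}

\begin{proof}
By Lemma \ref{open} and Proposition \ref{step}, every $x\in\Omega_G$ has an open neighborhood on whose closed points $R\mapsto\Gamma_R$ is constant. Since closed points are dense, this map extends to a locally constant function on $\Omega_G$.
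\end{proof}

The parabolic subgroups used at different points of a path from $P$ to $Q$ need not be related to each other. They need not even be of the same type.

\section{Strong Approximation}

We now prove the two main theorems. Let $S$ be a finite set of closed points of $C$, and denote by $\overline{G(F)}$ the closure of $G(F)$ in $G(\Ad^S)$.

\begin{thm}\label{closure}
Let $P\notin S$ be a closed point in $\Omega_G$. Then $G(F_P)^+\subseteq\overline{G(F)}$ if and only if the connected component of $P$ in $\Omega_G$ meets $S$.
\end{thm}

\begin{proof}
If this component contains a point $Q\in S$, then $G(F_P)^+\subseteq\Gamma_P=\Gamma_Q$ by Corollary \ref{move}. The projection $G(\Ad)\to G(\Ad^S)$ maps $\Gamma_Q$ into $\overline{G(F)}$, which proves one implication.

Suppose now that the component of $P$ does not meet $S$, and that nevertheless $G(F_P)^+\subseteq\overline{G(F)}$. Let $H$ be the group of elements of $G(F)$ whose entries have no pole outside $S$. By (G1), there is an injective polynomial map $v:F_P\to G(F_P)^+$ with $v(0)=1$. After rescaling the variable, its coefficients lie in $\cO_P$. For $\nu\geqslant1$, let $\pi_\nu:M_n(\cO_P)\to M_n(\cO_P/\mathfrak{m}_P^\nu)$ be the reduction map. Our assumption implies that
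\begin{equation}\label{jets}
\pi_\nu(v(\cO_P))\subseteq\pi_\nu(H)\quad\text{for all }\nu.
\end{equation}
Set $S_0=S\setminus\Omega_G$. By (G2), the entries of the elements of $H$ have poles of bounded order at the points of $S_0$.

\emph{First case: $S=S_0$.} Then $H$ lies in a finite-dimensional $K$-vector space. Let $\varpi$ be a uniformizer at $P$. The matrices $v(\varpi^j)-1$ are non-zero and tend to $0$, so they span an infinite-dimensional $K$-vector space. This contradicts \eqref{jets} for large $\nu$.

If $K$ is archimedean, then $G$ is quasi-split at every closed point with residue field $\mathbb{C}$. These points form a connected dense subset of $\Can$, so $\Omega_G$ is connected, and only the first case can occur.

\emph{Second case: there is a point $Q_1\in S\cap\Omega_G$.} Then $K$ is non-archimedean. Choose a finite connected graph $\Delta\subset\Can$ which contains $S\cup\{P\}$, as well as every arc of $\Can$ joining two of its points. Let $\Delta_0$ be the connected component of $P$ in $\Delta\cap\Omega_G$. It does not meet $S$. Its boundary in $\Delta$ is finite and disjoint from $\Omega_G$. Let $Z$ be the set of those boundary points which are not closed points of $C$, and let $O$ be the connected component of $P$ in $\Can\setminus Z$.

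We claim that $O\cap S\subseteq S_0$. Let $Q\in O\cap S$, and join $P$ to $Q$ by an arc in $O$. This arc lies in $\Delta$, so it meets the boundary of $\Delta_0$. As it avoids $Z$, it does so at a closed point of $C$. A closed point is never interior to an arc, so this point is $Q$. Hence $Q\notin\Omega_G$, as claimed. In particular $Q_1\notin O$, and therefore $Z\neq\emptyset$.

Choose $\varphi\in F$ which is regular outside $Q_1$, is a unit at $P$, and vanishes to high order on $S_0$. For $\gamma\in H$, the entries of $\varphi\gamma$ have no pole in $O$. By (G2), they are bounded on $Z$ independently of $\gamma$. By Lemma \ref{max}, they are uniformly bounded on $O$, hence on a chart $V\subseteq O$ containing $P$. The map $\cO(V)\to\cO_P/\mathfrak{m}_P^\nu$ is a continuous map of $K$-Banach spaces, and $\varphi$ is invertible in its target. So $\pi_\nu(H)$ is a bounded subset of the finite-dimensional $K$-vector space $M_n(\cO_P/\mathfrak{m}_P^\nu)$.

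On the other hand, for large $\nu$ the map $K\to M_n(\cO_P/\mathfrak{m}_P^\nu)$, $\lambda\mapsto\pi_\nu(v(\lambda))$, is a non-constant polynomial. Its image is unbounded, which contradicts \eqref{jets}.
\end{proof}

\begin{thm}\label{main}
The group $G$ has strong approximation off $S$ if and only if both of the following conditions hold:
\begin{enumerate}
\item $G$ has weak approximation off $S$;
\item $S$ meets every connected component of $\Omega_G$.
\end{enumerate}
\end{thm}

\begin{proof}
Strong approximation implies (1). Each component of $\Omega_G$ is open, so it contains a closed point outside $S$. Hence (2) follows from Theorem \ref{closure}.

Conversely, assume (1) and (2). By Theorem \ref{closure}, the group $\overline{G(F)}$ contains $G(F_R)^+$ for every closed point $R\notin S$; for $R\notin\Omega_G$ this subgroup is trivial. Let $g\in G(\Ad^S)$, and let $D$ be an effective divisor. Choose a finite set $\Sigma$ of closed points, disjoint from $S$, such that for $R\notin S\cup\Sigma$ the closure $\mathcal{G}$ of $G$ in $\mathrm{SL}_{n,\cO_R}$ is semisimple and $\cU_R(D)=\mathcal{G}(\cO_R)$.

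By (1), there is $\gamma\in G(F)$ with $\gamma^{-1}g_R\in\cU_R(D)$ for all $R\in\Sigma$. For $R\notin S\cup\Sigma$, (G3) gives $h_R\in G(F_R)^+$ with $\gamma^{-1}g_R\in h_R\,\cU_R(D)$, and we may take $h_R=1$ for almost all $R$. Then $\gamma\prod_Rh_R$ belongs both to $\overline{G(F)}$ and to $g\prod_{R\notin S}\cU_R(D)$. Since $D$ was arbitrary, $g\in\overline{G(F)}$.
\end{proof}

\begin{cor}\label{yes}
Suppose $\Omega_G=\Can$, and $G(F_P)=G(F_P)^+$ for every closed point $P$. Then $G$ has strong approximation off every non-empty $S$.
\end{cor}

\begin{proof}
As $\Can$ is connected, Theorem \ref{closure} shows that $\overline{G(F)}$ contains $G(F_P)$ for all $P\notin S$. These subgroups generate a dense subgroup of $G(\Ad^S)$.
\end{proof}

\begin{cor}\label{no}
Suppose $K$ is non-archimedean, and $G$ is anisotropic over $F_x$ for some point $x$ of type 2. Then $G$ does not have strong approximation off any finite set.
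\end{cor}

\begin{proof}
The space $\Can\setminus\{x\}$ has infinitely many connected components, and each of them meets $\Omega_G$ by Lemma \ref{open}. So $\Omega_G$ has infinitely many components, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}
A semisimple simply connected $F$-group is a product of Weil restrictions of absolutely almost simple groups over finite separable extensions of $F$. If $K$ is perfect, these extensions are function fields of smooth projective curves over finite extensions of $K$. Theorem \ref{main}, applied to each factor, then covers all semisimple simply connected groups.
\end{rem}

\section{Applications}

We make the criterion explicit for real curves, for spin groups, and for one family of groups of type $A_5$.

\begin{cor}\label{real}
Suppose $K=\mathbb{R}$. Then $G$ has strong approximation off $S$ if and only if it is isotropic over $F_Q$ for some $Q\in S$.
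\end{cor}

\begin{proof}
We saw in the proof of Theorem \ref{closure} that $\Omega_G$ is connected and non-empty. Connected linear groups over the function field of a real curve have weak approximation, by Colliot-Th\'el\`ene \cite{CT96}. We conclude by Theorem \ref{main}.
\end{proof}

\begin{cor}\label{spin}
Suppose $K$ is discretely valued, with residue characteristic different from $2$. Let $q$ be a regular quadratic form over $F$ of dimension $3$ or at least $5$, and let $S\neq\emptyset$. Then $G=\mathrm{Spin}(q)$ has strong approximation off $S$ if and only if $q$ is isotropic over $F$.
\end{cor}

\begin{proof}
The group $G$ is isotropic over a field $E$ exactly when $q$ is, and it is classical that $G(E)=G(E)^+$ in that case; see \cite{Gil}. So if $q$ is isotropic over $F$, Corollary \ref{yes} applies. This direction was already known.

Suppose $q=\langle a_1,\dots,a_r\rangle$ is anisotropic over $F$. By Corollary \ref{no}, it is enough to find a point of type 2 at which $q$ stays anisotropic. We follow the proof of \cite[Theorem 3.1]{CTPS}. Choose a regular projective model $\mathscr{C}$ of $C$ over the valuation ring of $K$, on which the closed fiber and the divisors of the $a_i$ are supported on a strict normal crossings divisor. The components of the closed fiber define points of type 2. Assume that $q$ is isotropic at all of them.

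Let $m$ be a closed point of $\mathscr{C}$. There are regular parameters $x,y$ at $m$ such that $x=0$ is a component of the closed fiber and
$$q\cong q_1\perp xq_2\perp yq_3\perp xyq_4,$$
where the $q_i$ are diagonal with coefficients that are units at $m$. Apply Springer's theorem to the valuation defined by $x$, and then to the valuation defined by $y$ on its residue field. We find that some $q_i$ is isotropic over the residue field of $m$. By Hensel's lemma, $q$ is isotropic over $\mathrm{Frac}\,\widehat{\cO}_{\mathscr{C},m}$.

Thus $q$ is isotropic over the fraction field of the completed local ring at every point of the closed fiber. Since $\dim q\neq2$, the local-global principle of \cite[Theorem 9.1]{HHK15}, applied to the action of $\mathrm{SO}(q)$ on the projective quadric, shows that $q$ is isotropic over $F$. This is a contradiction.
\end{proof}

\begin{ex}\label{pfister}
Let $p$ be odd, $F=\mathbb{Q}_p(t)$, and let $e\in\mathbb{Z}_p^\times$ be a non-square. The form
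$$q=\langle1,-e\rangle\otimes\langle1,-p\rangle\otimes\langle1,-t\rangle$$
is anisotropic over $\mathbb{Q}_p(\!(t)\!)$, hence over $F$. At a closed point $P\neq0,\infty$, it reduces to a form of dimension $8$ over a $p$-adic field, so it is isotropic over $F_P$. Thus $\mathrm{Spin}(q)$ is isotropic at all closed points but two, and has strong approximation off no finite set.
\end{ex}

\begin{ex}\label{six}
Let $K$ be discretely valued with uniformizer $\varpi$ and residue characteristic different from $2$ and $3$. Suppose $K$ contains the cube roots of unity, and set $F=K(t)$. Consider the symbol algebras
$$B_2=(\varpi,t)_2,\qquad B_3=\Bigl(\varpi,\,1-\frac{\varpi}{t-1}\Bigr)_3.$$
They are ramified at $t=0$ and $t=1$ respectively. So $B=B_2\otimes_FB_3$ is a division algebra of degree $6$, and $G=\mathrm{SL}_1(B)$ is anisotropic over $F$.

Let $x\in\mathbb{P}^{1,\mathrm{an}}_K$. If $|(t-1)(x)|<1$, then $t$ is a square in $F_x$, and $B_2$ splits over $F_x$. Otherwise $1-\varpi/(t-1)$ is a cube in $F_x$, and $B_3$ splits over $F_x$. Hence $\Omega_G=\mathbb{P}^{1,\mathrm{an}}_K$. For a closed point $P$, the quotient $G(F_P)/G(F_P)^+$ is $\mathrm{SK}_1(B\otimes_FF_P)$. It is trivial by Wang's theorem \cite{Wan}, because the index is square-free. By Corollary \ref{yes}, the $F$-anisotropic group $G$ has strong approximation off every non-empty finite set of closed points.
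\end{ex}

\end{document}
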